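# THE WHOLE SUBCRITICAL REGIME OF THE POISSON BOOLEAN MODEL

Claude

*Autonomous unpublished manuscript*

We study the Poisson Boolean model in dimension $d\ge2$, assuming only that the radius $R$ satisfies $E(R^d)<\infty$. We prove that the percolation threshold $\lambda_c$ equals the threshold for crossing large annuli. Consequently, at every density below $\lambda_c$, the diameter of the cluster of the origin has a finite moment of order $s$ exactly when $E(R^{d+s})$ is finite. We also prove that there is no percolation at $\lambda_c$.

**1. Introduction.** Place balls with independent radii, distributed as $R$, at the points of a Poisson process of density $\lambda$ on $\mathbb R^d$. Let $S$ be the component of the origin in their union and let $D$ be its diameter. In [5], Gouéré proved that the critical density $\lambda_c$ is positive if and only if $E(R^d)$ is finite. He also proved that $D^s$ is integrable for *small* $\lambda$ if and only if $E(R^{d+s})$ is finite. In this paper, we obtain this equivalence for *every* $\lambda<\lambda_c$.

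Let $\widehat\lambda_c\le\lambda_c$ be the density below which large annuli are crossed with vanishing probability. In [6], Gouéré and Théret established the equivalence for $\lambda<\widehat\lambda_c$. The question is thus whether $\widehat\lambda_c=\lambda_c$. This is classical for bounded radii (see [13, 17]). In [1], Ahlberg, Tassion and Teixeira proved it for $d=2$. In [3], Duminil-Copin, Raoufi and Tassion proved it when $E(R^{5d-3})$ is finite. In [2], Dembin and Tassion proved it for exact power laws, apart from an unidentified countable set of exponents. We prove it for every law with $E(R^d)<\infty$.

We also show that $S$ is almost surely bounded at $\lambda_c$. This was known for $d=2$ [1] and for constant radii in high dimension [8]. Here we adapt the scheme of Kozma and Nitzan [10], as was done on lattices in [14] and by Pei [15]. The scheme rests on an inequality conjectured in [10] and proved in 2026 (see [12, 14]). We quote its hypergraph version from the preprint [14]. Our results below $\lambda_c$ do not use it.

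The main difficulty is the equality $\widehat\lambda_c=\lambda_c$. From [2] we take the idea of combining truncation of the radii, a sharp threshold theorem and a Grimmett–Marstrand exploration [7]. The obstacle met in [2] is that a few large balls can prevent a sharp threshold in $\lambda$. We use a theorem of Keevash, Lifshitz, Long and Minzer [9] to show that, when this happens, two distant balls are connected with fairly large probability (Proposition 3.5). If $\widehat\lambda_c<\lambda_c$, such connections exist at all scales. Chaining them gives arms whose probability decays with an arbitrarily small exponent, and a second moment argument then forces percolation below $\lambda_c$.

**2. Notation and statement of the main results.** Fix $d\ge2$ and a probability measure $\nu$ on $]0,+\infty[$, the law of $R$. We assume that $E(R^d)<\infty$, since otherwise the balls cover $\mathbb R^d$. We write $B(x,r)$ and $\bar B(x,r)$ for open and closed Euclidean balls, abbreviated to $B_r$ and $\bar B_r$ when $x=0$.

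Under $P_\lambda$, let $\xi$ be a Poisson process on $\mathbb R^d\times]0,+\infty[$ with intensity $\lambda\,dc\,\nu(dr)$. We identify $(c,r)$ with $B(c,r)$. A *path* is a nonempty finite sequence of distinct balls in which consecutive balls meet. We write $A\leftrightarrow A'$ if $A$ meets $A'$, or if some path has its first ball meeting $A$ and its last ball meeting $A'$. Percolation is the event that $S$ is unbounded. Set
$$\lambda_c=\sup\{\lambda:P_\lambda(\text{percolation})=0\},\qquad \pi_\lambda(L)=P_\lambda(B_L\leftrightarrow B_{2L}^c),$$
and let $\widehat\lambda_c$ be the supremum of the $\lambda$ for which $\pi_\lambda(L)\to0$ as $L\to\infty$. By [5] and [13], $0<\lambda_c<\infty$.

THEOREM 2.1. *The probability $\pi_\lambda(L)$ tends to $0$ as $L\to\infty$ if and only if $\lambda<\lambda_c$. In particular, $\widehat\lambda_c=\lambda_c$.*

THEOREM 2.2. *For all $s>0$ and all $\lambda\in]0,\lambda_c[$, the following are equivalent:*

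1. *$E(R^{d+s})$ is finite;*
2. *$E_\lambda(D^s)$ is finite.*

*Moreover, $E_{\lambda_c}(D^{d-1})$ is infinite.*

THEOREM 2.3. *One has $P_\lambda(\text{percolation})=0$ if and only if $\lambda\le\lambda_c$.*

**3. Proofs.** Theorems 2.1 and 2.2 are proved in Section 3.4, and Theorem 2.3 in Section 3.5.

We denote by $\xi^r$ the balls of radius at most $r$, by $\xi(W)$ those centered in $W$, and by $\xi^r(W)$ those with both properties. Let $\pi^r_\lambda(L)$ be the analogue of $\pi_\lambda(L)$ for $\xi^r$, and set
$$\theta^r_\lambda(t)=P_\lambda(\bar B_r\leftrightarrow B_t^c\text{ in }\xi^r),$$
$$\tau^r_\lambda(t,L)=P_\lambda\big(\bar B_r\leftrightarrow\bar B(x,r)\text{ in }\xi^r(B_L)\big),\quad\text{where }\|x\|=t.$$
The constants $c,C$ may change from line to line. They depend only on $d$, $\nu$ and the densities that have been fixed.

Put $\bar\nu(r)=\nu(]r,+\infty[)$. The mean number of balls of radius greater than $r$ that meet $B_L$ is at most
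$$C\Big(L^d\bar\nu(r)+\int_{]r,+\infty[}\rho^d\,\nu(d\rho)\Big).\tag{1}$$
This tends to $0$ when $r\to\infty$ with $L/r$ fixed.

We use the Mecke and Russo formulas and the FKG inequality [11], as well as the BK inequality [16]. By FKG, if a union of $n$ increasing events has probability at least $1-q$, then one of them has probability at least $1-q^{1/n}$. This is the *square root trick*.

We also use the following *exploration principle* ([7], Lemma 1). Test sites of $\mathbb Z^2$ one at a time, starting with the origin and always continuing with an untested neighbor of an accepted site. If each test accepts with conditional probability at least $9/10$, then infinitely many sites are accepted with positive probability.

3.1. *Proof of some preliminary estimates.* The three lemmas of this subsection put known results in the form we need. The first is the renormalization of [5] (see also [6]).

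LEMMA 3.1. *There exist $\varepsilon_*\in]0,1[$ and $L_*$ with the following property. Let $\lambda\le2\lambda_c$, and assume that $\pi_\lambda(L)\le\varepsilon_*$ for some $L\ge L_*$. Then $\pi_\lambda$ tends to $0$, and $E_\lambda(D^s)$ is finite whenever $E(R^{d+s})$ is.*

PROOF. Let $q(\alpha)=P_\lambda(B_\alpha\leftrightarrow B_{8\alpha}^c\text{ in }\xi(B_{10\alpha}))$ and $e(\alpha)=\int_\alpha^\infty r^d\nu(dr)$. Proposition 3.1 of [5] gives
$$q(10\alpha)\le Cq(\alpha)^2+Ce(\alpha),\qquad P_\lambda(D\ge18\alpha)\le q(\alpha)+Ce(\alpha).$$
By covering $B_\alpha$ with balls of radius $L$, we have $q(\alpha)\le C\pi_\lambda(L)$ on $[L,10L]$. For suitable $\varepsilon_*$ and $L_*$, Lemma 3.7 of [5] therefore applies to $\alpha\mapsto Cq(L\alpha)$. It shows that $q\to0$, and that $\alpha^{s-1}q(\alpha)$ is integrable at infinity if $\alpha^{s-1}e(\alpha)$ is. This gives the moment bound. Another covering and Lemma 3.4 of [5] give $\pi_\lambda(10\alpha)\le Cq(\alpha)+Ce(\alpha)$. □

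The second is the argument of Duminil-Copin and Tassion [4], adapted to the Boolean model by Ziesche [17].

LEMMA 3.2. *Let $0<\lambda<\lambda'$ and $\ell\ge2r$. If $\theta^r_{\lambda'}(\ell)\le(\lambda'-\lambda)/(4\lambda')$, then $\theta^r_\lambda(t)\le2^{1-t/(2\ell)}$ for all $t>0$.*

PROOF. By the mean value theorem, $\mu\,\partial_\mu\theta^r_\mu(\ell)\le1/4$ for some $\mu\in]\lambda,\lambda'[$. We work with $\xi^r$ at density $\mu$. For a fixed set $\Delta\supset B_\ell^c$ disjoint from $\bar B_r$, let $\varphi(\Delta)$ be the mean number of balls $b$ that meet $\Delta$ and satisfy $\bar B_r\leftrightarrow b$ through balls avoiding $\Delta$.

Let $\Delta_*$ be the union of $B_\ell^c$ and the balls connected to it. Given $\Delta_*$, the balls avoiding it form a Poisson process with the original intensity. Russo's formula thus gives
$$E_\mu\big(\varphi(\Delta_*)1_{\Delta_*\cap\bar B_r=\varnothing}\big)=\mu\,\partial_\mu\theta^r_\mu(\ell)\le1/4.$$
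The event in the indicator has probability at least $3/4$. Hence $\varphi(\Delta)\le1/2$ for some fixed $\Delta$.

Let $t>2\ell$. On a path from $\bar B_r$ to $B_t^c$, the first ball meeting $\Delta$ is centered in $B_{2\ell}$. The Mecke formula and the BK inequality give $\theta^r_\mu(t)\le\varphi(\Delta)\theta^r_\mu(t-2\ell)$. We conclude by iterating. □

The third is a Poisson version of Theorem 1.5 of [9]. Let $\mu_p$ be the Bernoulli product measure with parameter $p\le1/2$ on a finite cube. For an increasing Boolean function $f$, that theorem reads as follows, with $C_0$ an absolute constant. If $K\ge1$ and $p\,\partial_p\mu_p(f)<K\mu_p(f)$, then one can set at most $C_0K$ coordinates to $1$ so that the mean of $f$ becomes at least $e^{-C_0K}$.

LEMMA 3.3. *Let $W$ be bounded and open. Let $G$ be an increasing event for $\xi^r(W)$ that is stable under small perturbations of the centers and radii. Let $\lambda<\lambda'$ and $K\ge1$. If $P_\lambda(G)>(\lambda/\lambda')^KP_{\lambda'}(G)$, then there is a set $I$ of at most $C_0K$ balls, centered in $W$ and of radii at most $r$, such that*
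$$P_{\lambda'}(\xi^r(W)\cup I\in G)\ge e^{-C_0K}.$$

PROOF. Parametrize the radii by $]0,1[$ through the quantile function of $\nu$. Take the product of a cube containing $W$ with $]0,1[$, and cut it into $n^{d+1}$ equal cells. For a set of cells, let $f_n=1$ if every choice of one point in each of them realizes $G$, and $f_n=0$ otherwise. The function $f_n$ is increasing. Evaluated at the set of occupied cells, it is at most $1_G$. It converges almost surely to $1_G$, because the quantile function is continuous almost everywhere.

Let $p,p'$ be the occupation probabilities of a cell at densities $\lambda,\lambda'$. For large $n$ we have $\mu_p(f_n)>(p/p')^K\mu_{p'}(f_n)$. The quoted theorem then applies at some parameter in $]p,p'[$, and its conclusion persists at $p'$ by monotonicity. Choose one point in each of the cells it provides, and discard the balls that are too large or centered outside $W$. □

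3.2. *Proof of a finite-size criterion.* Let $r\ge0$. A set $F$ *$r$-reaches* a point $y$ if some path has its first ball meeting $F+\bar B_r$ and its last ball containing $\bar B(y,r)$. We use two notions of a *spread* finite set:

(a) its points are at mutual distances greater than a given number;

(b) the orthogonal projections of its points on some line are at mutual distances greater than $1$.

Each notion is preserved by isometries, by small perturbations and by taking subsets. The following proposition holds for either of them.

PROPOSITION 3.4. *Let $\lambda<\lambda_c$. There exist $\varepsilon\in]0,1/4[$ and an integer $C_1$, depending only on $d,\nu,\lambda$, with the following property. Let $\alpha>0$ and $0\le r\le\varepsilon\alpha$. Let $h\ge2$ and $m\ge1$ be integers, and put $Q=C_1h^{d+2}$. Assume that $B_{\varepsilon\alpha}$ contains a spread set of $m$ points. Then, for some such set $F$, the following event has $P_\lambda$-probability less than $1-e^{-Q}$:*
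$$\{\text{in }\xi(B_{h\alpha}),\ F\ r\text{-reaches every point of some spread set of }Qm\text{ points of }B_{h\alpha}\setminus B_\alpha\}.$$
*One can moreover require that $C_1\ge2/\varepsilon$.*

PROOF. Fix $\delta>0$ with $(1+\delta)^{d+1}\lambda<\lambda_c$. By scaling, the model with density $(1+\delta)\lambda$ and *enlarged* radii $(1+\delta)R$ does not percolate. Choose $\varepsilon$ so that $\log(1/(4\varepsilon))\ge4/\delta$. Cover $B_{h\alpha}\setminus B_\alpha$ by $N\le Ch^d$ balls $B(z,\varepsilon\alpha)$ centered in this annulus. Put $n=48h$ and $n'=\lceil n/\delta\rceil$. Choose $C_1\ge2/\varepsilon$ so that, for all $h$,
$$Q\ge Nn'\qquad\text{and}\qquad3h\,e^{-Q/(Nn')}\le1/10.\tag{2}$$
A *seed at $x$* is a spread set of $m$ points of $B(x,\varepsilon\alpha)$. Assume that the conclusion fails for every seed at $0$. We show that the enlarged model percolates.

*Step 1: choosing the direction.* Let $F$ be a seed at $0$. By the pigeonhole principle and the square root trick, there is a $z$ such that, with probability at least $1-e^{-Q/N}$, the set $F$ $r$-reaches a spread set of $n'm$ points of $B(z,\varepsilon\alpha)\setminus B_\alpha$.

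Let $z'$ be any point with $\|z'\|=\|z\|$. Define $\Psi(x)$ by rotating $x$, in a fixed plane through $0,z,z'$, by an angle depending on $\|x\|$. This angle is $0$ for $\|x\|\le2\varepsilon\alpha$, is the angle from $z$ to $z'$ for $\|x\|\ge\alpha/2$, and is affine in $\log\|x\|$ in between. The map $\Psi$ preserves norms and Lebesgue measure. It is $(1+\delta)$-Lipschitz by the choice of $\varepsilon$.

Replace each ball $B(c,\rho)$ by $B(\Psi(c),(1+\delta)\rho)$, which contains its image under $\Psi$. We see that, with enlarged radii, the above estimate holds with $z'$ in place of $z$.

*Step 2: thinning.* Let $\Gamma\supset F+\bar B_r$ be a fixed set. Split the balls meeting $\Gamma$ uniformly at random into $n'$ classes. Cut each path at its last ball meeting $\Gamma$. What remains uses one class and balls avoiding $\Gamma$, so one class accounts for at least $m$ of the $n'm$ points.

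The square root trick now gives the following statement for the enlarged balls centered in $B_{h\alpha}$. Suppose that those meeting $\Gamma$ have density $\lambda/n'$ and the others have density $\lambda$. Then, with probability at least $1-e^{-Q/(Nn')}$, there is a seed $F'$ at $z'$ such that each $\bar B(y,r)$, $y\in F'$, lies in a ball connected to $\Gamma$.

*Step 3: exploration.* Take the enlarged model at density $(1+\delta)\lambda$, and give its balls independent uniform labels in $[0,1+\delta]$. Embed $3h\alpha\mathbb Z^2$ in $\mathbb R^d$. Each accepted site will own a seed at a point within distance $h\alpha$ of it. Accept the origin, with an arbitrary seed $F_0$ at $0$. At any time, let $\Gamma$ be the union of $F_0+\bar B_r$ and the revealed balls. All seeds can be taken with rational coordinates, so the choices below are measurable.

To test a site $w$, start from the seed of an accepted neighbor. While the current seed is at a point $x$ with $\|x-w\|>h\alpha$, make a *move*: look for a new seed at the point $x'$ of the segment $[x,w]$ whose distance from $x$ is the number $\|z\|\in[\alpha,h\alpha]$ given by Step 1. Accept $w$ if all the moves succeed. There are at most $3h$ moves, and their *windows* $B(x,h\alpha)$ lie in $B(w,5h\alpha)$. Over the whole exploration, a point thus belongs to at most $16\cdot3h=n$ windows.

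A move is carried out as follows. Call a ball centered in the window *admissible* if its label is at most $1+i\delta/n$, where $i$ counts the windows so far, including this one, that contain its center. Reveal the admissible balls meeting $\Gamma$, add them to $\Gamma$, and repeat until no new ball appears. The move succeeds if there is a seed $F'$ at $x'$ with each $\bar B(y,r)$, $y\in F'$, inside a revealed ball.

Earlier moves inspected only balls meeting $\Gamma$, and only with labels at most $1+(i-1)\delta/n$. Given the past, the uninspected admissible balls therefore dominate the process of Step 2. By (2), each test accepts with conditional probability at least $9/10$. Hence $\Gamma$ is unbounded with positive probability. Only finitely many balls meet $F_0+\bar B_r$, so the enlarged model percolates. This is a contradiction. □

3.3. *Proof of a lower bound on the two-point function.* In this subsection, $\nu$ has no atoms. For $j\in\mathbb Z$, define a radius $r_j$, and the spacing $a_j$ of the balls larger than $r_j$, by
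$$r_j/\bar\nu(r_j)=2^j,\qquad a_j=\bar\nu(r_j)^{-1/d}.$$
Both sequences are nondecreasing and $r_ja_j^d=2^j$. The ratio $(r_j/a_j)^d\le\int_{]r_j,+\infty[}\rho^d\nu(d\rho)$ is bounded and tends to $0$ as $j\to+\infty$. Therefore
$$r_{j+1}\le2r_j,\qquad a_{j+1}^d\le2a_j^d,\qquad r_j\le C2^{j/(d+1)},\qquad\lim_{j\to+\infty}2^{-j/(d+1)}a_j=\infty.\tag{3}$$

The purpose of this subsection is the following result.

PROPOSITION 3.5. *Let $\lambda<\lambda'<\lambda_c$, $0<\beta<1/(d+1)$ and $\eta>0$. Every large enough integer $K$ has the following property. Let $J\ge K$ and $2^{J/(d+1)}\le L\le a_J$. If $\pi^{r_{J-K}}_\lambda(L)\ge\eta$, then there exist an integer $i\in[0,J-K]$ and a real $t\in[2^{-\beta(J-i)}L,L]$ such that*
$$\tau^{r_i}_{\lambda'}(t,L)\ge2^{-\beta(J-i)}.$$

We first show that, if the two-point function is small, a ball is rarely connected to a distant ball of comparable size.

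LEMMA 3.6. *Let $\lambda<\lambda'<\lambda_c$. The following holds for all large enough $M$, with $\sigma=\exp(-M^{d+3})$. Assume that $0<r'\le r\le e^Mr'$, that $r\le\sigma\ell$, and that*
$$\tau^r_{\lambda'}(t,40\ell)\le\sigma^{4d}\quad\text{for all }t\in[\sigma\ell,40\ell].\tag{4}$$
*Then, with $P_\lambda$-probability at least $1-e^{-M}$, the origin $r'$-reaches in $\xi^r(B_{6\ell})$ no point $y$ with $2\ell\le\|y\|\le5\ell$.*

PROOF. Here a set is spread if its mutual distances exceed $\sigma\ell$.

*Step 1.* For an integer $1\le h\le M^2$, consider the points of $B_{20\ell}\setminus B_{\ell/h}$ that the origin $r'$-reaches in $\xi^r(B_{20\ell})$. Let $X_h$ be the largest cardinality of a spread set of such points. A volume bound gives $X_h\le\sigma^{-2d}$. We claim that
$$E_{\lambda'}(X_h)\le\exp(Ch^{d+2})\,M^{d+3}.\tag{5}$$
We use Proposition 3.4 at density $\lambda'$, with $\alpha=\ell/(2h)$, and with $r'$ and $42h$ in place of $r$ and $h$. Put $Q=C_1(42h)^{d+2}$ and $A=8Qe^Q$. Summing over $n\le\sigma^{-2d}$, it suffices to show that $P_{\lambda'}(X_h\ge n)<A/n$.

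Suppose that $p=P_{\lambda'}(X_h\ge n)\ge A/n$. Then $n\ge A$, and $m=\lfloor n/Q\rfloor$ satisfies $mp\ge4e^Q$. Since $p>0$ and $Q\ge N$ in (2), the pigeonhole principle shows that $B_{\varepsilon\alpha}$ contains spread sets of $m$ points. Let $F$ be any of them. For $x\in F$, let $G_x$ be the event $\{X_h\ge n\}$ translated by $x$.

If $G_x$ and $G_y$ both occur, either they occur disjointly, or $\bar B(x,r)\leftrightarrow\bar B(y,r)$ in $\xi^r(B(x,40\ell))$. By BK and (4), $P_{\lambda'}(G_x\cap G_y)\le p^2+\sigma^{4d}$ for $x\ne y$. By Chebyshev's inequality, the probability that no $G_x$ occurs is at most
$$\frac1{mp}+\frac{\sigma^{4d}}{p^2}\le\frac{e^{-Q}}4+\frac1{A^2}\le e^{-Q}.$$
Each $G_x$ implies the event of Proposition 3.4. This contradiction proves (5).

*Step 2.* For $2\ell\le\|z\|\le5\ell$, let $H_z$ be the event that the origin $r'$-reaches a point of $B(z,\sigma\ell)$ in $\xi^r(B_{6\ell})$. We claim that
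$$P_\lambda(H_z)\le e^{-2M}P_{\lambda'}(H_z).\tag{6}$$
Otherwise, Lemma 3.3 gives a set $I$ of at most $CM$ balls whose addition makes the $P_{\lambda'}$-probability of $H_z$ at least $e^{-CM}$. Put $h=\operatorname{card}I+1$.

Given a path realizing $H_z$, list the origin, then the centers of its balls from $I$ in order, then $z$. Two consecutive points of the list are at distance at least $2\ell/h$, which is much larger than $\sigma\ell$. Between them the path is nonempty and uses only balls of $\xi^r(B_{6\ell})$. By (4), such a connection between two points other than the final point $z$ has probability at most $h^2\sigma^{4d}$, which is negligible compared with $e^{-CM}$.

Hence there is a fixed $x'\in B_{6\ell}$, with $\|x'-z\|\ge2\ell/h$, such that the following has probability at least $e^{-CM}$: a path of $\xi^r(B_{6\ell})$ goes from $\bar B(x',r)$ to a ball containing $\bar B(y,r')$ for some $y\in B(z,\sigma\ell)$. Cover $\bar B(x',r)$ by at most $(3e^M)^d$ closed balls of radius $r'$ centered in it. The center $x$ of one of them $r'$-reaches a point of $B(z,\sigma\ell)$ in $\xi^r(B(x,20\ell))$ with probability at least $e^{-CM}$.

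By isotropy, the same holds when $z$ is replaced by any point of the sphere through $z$ centered at $x$. This sphere carries at least $1/(h\sigma)$ points at mutual distances greater than $3\sigma\ell$. Thus $E_{\lambda'}(X_h)\ge\exp(M^{d+3}-CM)$. Since $h\le CM$, this contradicts (5) and proves (6).

*Step 3.* Let $Z$ be a maximal subset of $\{2\ell\le\|z\|\le5\ell\}$ with mutual distances at least $\sigma\ell$. The balls $B(z,\sigma\ell)$, $z\in Z$, cover this annulus, and $\sum_{z\in Z}1_{H_z}\le CX_1$. By (5) and (6),
$$\sum_{z\in Z}P_\lambda(H_z)\le Ce^{-2M}M^{d+3}\le e^{-M}.\qquad\square$$

PROOF OF PROPOSITION 3.5. Assume that no such $i$ and $t$ exist. Let $\mu=(\lambda+\lambda')/2$. For $k\ge K$, set
$$\mu_k=\mu-\sum_{n\ge k}n^{-2},\qquad\ell_k=2^{-\beta k/2}L.$$
All the estimates below hold for large $K$, uniformly in $J$ and $L$. In particular $\mu_k\ge\lambda$, and $r_{J-k}\le2^{-\beta k}L$ by (3). We prove by descending induction on $k\ge K$ that
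$$\theta^{r_{J-k}}_{\mu_k}(t)\le2^{1-t/\ell_k}\quad\text{for all }t>0.\tag{7}$$

*The case $k\ge J$.* The quantity $\sup_{r\le r_0}\theta^r_{\lambda'}(Ar)$ tends to $0$ as $A\to\infty$. Indeed, for small $r$ the probability is at most $Cr^d$, and for the other $r$ we use the absence of percolation. Lemma 3.2 then gives $\theta^r_\mu(t)\le2^{1-t/(Cr)}$ for all $r\le r_0$. This implies (7).

*A consequence of (7).* Assume (7) for all indices $n\ge k$. Consider the event that some path of $\xi^{r_{J-k}}(B_{3L})$ has two centers at distance at least $2t$. The largest ball of this path has its radius in $]r_{J-n-1},r_{J-n}]$ for some $n\ge k$, and smaller balls connect it to distance $t$ from its center. Since $L\le a_J$, (3) shows that the mean number of balls in this range centered in $B_{3L}$ is at most $C2^n$. By the Mecke formula, at any density up to $\mu_k$, the event has probability at most
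$$C\sum_{n\ge k}2^{n-t/\ell_n}.\tag{8}$$

*The inductive step.* Let $K\le k<J$, and assume (7) for all larger indices. Set
$$k'=k+\lceil(4/\beta)\log_2k\rceil,\quad r=r_{J-k},\quad r'=r_{J-k'},\quad\ell=\ell_k/10,\quad M=(\log k)^2.$$
Then $r/r'\le2k^{4/\beta}\le e^M$. With $\sigma$ as in Lemma 3.6, we also have $r\le2^{-\beta k}L\le\sigma\ell$, $40\ell\le L$ and $2^{-\beta k}\le\sigma^{4d}$. Our assumption for $i=J-k$ thus gives (4), and Lemma 3.6 applies to the densities $\mu<\lambda'$.

Take a path of $\xi^r$ from $\bar B_r$ to $B_{5\ell}^c$. Stop it just before its first center of norm greater than $4\ell$, and consider its longest final stretch of centers of norm at least $3\ell$. There are two cases.

- The stretch contains a ball of radius greater than $r'$. Covering $\bar B_r$ by balls of radius $r'$ and using Lemma 3.6, we bound the probability of this case by $(3r/r')^de^{-M}$.
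- All its radii are at most $r'$. Then (8) applies with index $k'$ and $t=\ell/4$. Since $\ell_k/\ell_n\ge k^22^{\beta(n-k')/2}$ for $n\ge k'$, this case has probability at most $2^{-k}$ at density $\mu_{k+1}$.

Hence $\theta^r_{\mu_{k+1}}(5\ell)\le k^{-3}$. As $\mu_{k+1}-\mu_k=k^{-2}$, Lemma 3.2 gives (7).

Finally, (8) with $k=K$ and $t=L/4$ gives
$$\pi^{r_{J-K}}_\lambda(L)\le C\sum_{n\ge K}2^{\,n-2^{\beta n/2}/4}<\eta,$$
contrary to the hypothesis. □

3.4. *Proof of subcritical behavior below $\lambda_c$.* We must show that $\pi_{\lambda_1}\to0$ for every $\lambda_1<\lambda_c$. Multiply the radii by independent uniform variables on $[1,b]$, where $b>1$ and $b^d\lambda_1<\lambda_c$. Crossing probabilities increase and, by scaling, $\lambda_1$ remains below the critical density. We may therefore assume that $\nu$ has no atoms.

In the next three lemmas we suppose, for a contradiction, that $\pi_{\lambda_1}$ does not tend to $0$. By Lemma 3.1,
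$$\pi_{\lambda_1}(L)>\varepsilon_*\quad\text{for all }L\ge L_*.\tag{9}$$
Fix $\lambda_1<\lambda_2<\dots<\lambda_5<\lambda_c$, and put $\kappa=(\lambda_3/\lambda_4)^{1/d}$.

The first lemma says that most annuli are then crossed with probability close to $1$.

LEMMA 3.7. *Let $\eta\in]0,1[$. Let $\mathcal B$ be the set of $n\in\mathbb N$ such that $\pi_{\lambda_2}(L)\le1-\eta$ for some $L\in[2^n,2^{n+1}[$. Then $\mathcal B$ has density zero.*

PROOF. Fix $m$ with $(1-\eta)^m\le(\lambda_2-\lambda_1)/(4\lambda_2)$. It suffices to show that, for each $w$, the set $\mathcal B\cap[n,n+w]$ has fewer than $3m$ elements when $n$ is large.

If it has at least $3m$ elements, we can find $L_1,\dots,L_m$ in $[2^n,2^{n+w+1}[$ with $L_{i+1}\ge4L_i$ and $\pi_{\lambda_2}(L_i)\le1-\eta$. Let $r=2^{n-2}$. In $\xi^r$, the corresponding crossings depend on centers in disjoint annuli. Hence $\theta^r_{\lambda_2}(2^{w+4}r)\le(1-\eta)^m$. Lemma 3.2 and a covering give, for $A\ge1$,
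$$\pi^r_{\lambda_1}(Ar)\le CA^d2^{-A/2^{w+5}}.$$
Fix $A$, independent of $n$, so that this is at most $\varepsilon_*/2$. By (1), $\pi_{\lambda_1}(Ar)\le\varepsilon_*$ for large $n$, which contradicts (9). □

The second lemma links all scales by good two-point connections.

LEMMA 3.8. *Let $0<\beta<1/(d+1)$. For every large enough $j_*$, and then every large enough $J$, there exist $m\le\beta J$, integers $0\le j_0<j_*\le j_1<\dots<j_m=J$ and reals $0<t_k\le a_{j_k}$ such that*
$$\sum_{k=1}^m\log_2(a_{j_k}/t_k)\le3\beta J\tag{10}$$
*and, for $1\le k\le m$ and $t\in[\kappa t_k,t_k]$,*
$$\tau^{r_{j_{k-1}}}_{\lambda_4}(t,a_{j_k})\ge2^{-\beta(j_k-j_{k-1})}.\tag{11}$$

PROOF. We work at density $\lambda_2$. By (1), there is $\varepsilon_1\in]0,1/2]$ such that, for large $j$, a ball of radius greater than $r_j$ meets $B_{2\varepsilon_1a_j}$ with probability at most $\varepsilon_*/2$. Fix $K\ge\beta^{-1}\log_2(1/\varepsilon_1)$ as in Proposition 3.5, for the densities $\lambda_2<\lambda_3$ and the threshold $\varepsilon_*/2$.

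By (1) and (3), there is $\eta>0$ such that, for all $j$, no ball of radius greater than $r_{j-K}$ meets $B_{2a_j}$ with probability at least $2\eta$. Call $j$ *weak* if $\pi_{\lambda_2}(a_j)\le1-\eta$. Put $L_j=\varepsilon_1a_{j-K}$ if $j$ is weak, and $L_j=a_j$ otherwise. For large $j$ we have $2^{j/(d+1)}\le L_j\le a_j$ and
$$\pi^{r_{j-K}}_{\lambda_2}(L_j)\ge\varepsilon_*/2.$$
For weak $j$, this follows from (9). For the others, it follows from $\eta>1-\pi_{\lambda_2}(a_j)\ge2\eta\,(1-\pi^{r_{j-K}}_{\lambda_2}(a_j))$.

Starting from $J$, apply Proposition 3.5 repeatedly until the index falls below $j_*$. Each index $j_k$, with $L=L_{j_k}$, yields $j_{k-1}\le j_k-K$ and $t_k\ge2^{-\beta(j_k-j_{k-1})}L_{j_k}$. In particular $m\le J/K\le\beta J$. Multiplying all centers by a number in $[\kappa,1]$ preserves intersections and turns the density $\lambda_3$ into one at most $\lambda_4$. This gives (11).

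The sum in (10) is at most
$$\beta J+m\log_2(1/\varepsilon_1)+\sum_{k\ge1:\ j_k\text{ weak}}(\log_2a_{j_k}-\log_2a_{j_k-K}).$$
The second term is at most $\beta J$. The third is the total length of nonoverlapping subintervals of $[0,J+C]$, all within distance $K+1$ of $\mathcal B$. It is $o(J)$ by Lemma 3.7. □

The third lemma turns these connections into arm events whose probabilities decay very slowly.

LEMMA 3.9. *Let $\gamma\in]0,1[$. For arbitrarily large integers $n$, on a probability space carrying $\xi$ at density $\lambda_5$, there are events $G(x,n')$, indexed by $x\in\mathbb R^d$ and the integers $n'\le n$, such that:*

1. *$G(x,n')$ decreases with $n'$, and its probability $p(n')$ does not depend on $x$;*
2. *$G(x,n')$ and $G(y,n')$ are independent if $\|x-y\|\ge2^{n'+1}$;*
3. *$p(n)\ge2^{-n/2}$, and $p(n')\le2^{\gamma(n-n')}p(n)$ for all $n'\le n$;*
4. *on $G(x,n)$, one has $x\leftrightarrow B(x,2^{n-1})^c$ in $\xi(B(x,2^n))$.*

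PROOF. Apply Lemma 3.8 with a small $\beta$, chosen below, and with $j_*$ so large that $r_j\le a_j$ for $j\ge j_*$. Write $\xi=\omega\cup\zeta$, where $\omega$ and $\zeta$ are independent with densities $\lambda_4$ and $\lambda_5-\lambda_4$. Set
$$\rho_k=r_{j_k},\qquad\Lambda_k=\rho_0+a_{j_1}+\dots+a_{j_k},\qquad U_k=\{v:\kappa t_k\le\|v\|\le t_k,\ v_1\ge t_k/2\}.$$
Note that $\rho_k\le\Lambda_k$.

*Step 1: chains.* A *$k$-chain from $x$* is a sequence $y_0,\dots,y_k$ such that each $y_i$ is the center of a ball of $\zeta$ of radius greater than $\rho_i$, $y_0\in B(x,\rho_0)$, and, for $1\le i\le k$, we have $y_i\in y_{i-1}+U_i$ and
$$\bar B(y_{i-1},\rho_{i-1})\leftrightarrow\bar B(y_i,\rho_{i-1})\quad\text{in }\omega^{\rho_{i-1}}(B(y_{i-1},a_{j_i})).$$

Search for $y_0,y_1,\dots$ in $\zeta$ alone, each time taking the candidate with the smallest first coordinate. Each search takes place in a region not yet inspected. For $i\ge1$, the $i$th one thus succeeds with conditional probability at least $c\,(t_i/a_{j_i})^d$. The search for $y_0$ succeeds with probability bounded below in $J$. Given $\zeta$, FKG and (11) show that all the required connections hold with probability at least $2^{-\beta J}$. By (10), for large $J$,
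$$P(\text{there is an }m\text{-chain from }x)\ge2^{-C_2\beta J},\tag{12}$$
where $C_2$ does not depend on $\beta$. We choose $\beta$ so that $(9+C_2/\gamma)\beta<1/(4d+4)$.

*Step 2: the events.* If $2^n<\Lambda_0$, let $G(x,n)$ be the sure event. If $\Lambda_k\le2^n<\Lambda_{k+1}$ with $k<m$, let it be the event that some $k$-chain from $x$ satisfies
$$\bar B(y_k,\rho_k)\leftrightarrow B\big(y_k,\ \min(2^n-\Lambda_k,\ t_{k+1}/2)-\rho_k\big)^c\quad\text{in }\omega^{\rho_k},$$
a ball of nonpositive radius being empty. This event depends only on balls centered in $B(x,2^n)$, and it holds if there is a $(k+1)$-chain from $x$. This gives items 1 and 2. By (12), $f(n)=-\log_2p(n)$ is nondecreasing with values in $[0,C_2\beta J]$.

*Step 3: the scale.* We look for $n$ in $[J/(2d+2),J/(d+1)[$. For large $J$, every such $n$ satisfies $\Lambda_0\le2^n<\Lambda_m$ and $p(n)\ge2^{-n/2}$.

Item 4 holds if $8\Lambda_k\le2^n\le t_{k+1}/2$ for some $k$, because $x$ is then connected to distance $2^n-3\Lambda_k$. Among the $n$ with $\Lambda_k\le2^n<\Lambda_{k+1}$, this condition fails only if $2^n<8\Lambda_k$ or $t_{k+1}/2<2^n<2a_{j_{k+1}}$. By (10), this excludes at most $6m+3\beta J\le9\beta J$ integers in all.

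Next consider the $n$ for which $f(n)-f(n')>\gamma(n-n')$ for some $n'<n$. Starting from the largest, we can cover them greedily by disjoint intervals $]n',n]$ of this kind. There are thus at most $C_2\beta J/\gamma$ of them. By the choice of $\beta$, some $n$ in our range escapes both exclusions. □

PROOF OF THEOREM 2.1. We first complete the contradiction. We use Proposition 3.4 at density $\lambda_5$, with notion (b), $r=0$ and $h=9$, so that $Q=C_19^{d+2}$. Choose $\gamma\in]0,1/2[$ such that
$$\frac{(64Q)^{2\gamma}}{(1-2\gamma)(1-\gamma)}<\frac1{1-e^{-Q}}.$$
Take a large $n$ from Lemma 3.9, and put $\alpha=2^{n-3}$ and $m=\lfloor\alpha/Q\rfloor$. Since $Q\ge2/\varepsilon$, the ball $B_{\varepsilon\alpha}$ contains spread sets of $m$ points. Let $\{x_1,\dots,x_m\}$ be any of them, ordered so that $\|x_i-x_j\|>|i-j|$ for $i\ne j$. Let $Y$ count the events $G(x_i,n)$ that occur.

For $i\ne j$, take $n'$ with $|i-j|/4<2^{n'}\le|i-j|/2$. By items 1 to 3,
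$$P\big(G(x_i,n)\cap G(x_j,n)\big)\le p(n')^2\le p(n)^2\big(64Qm/|i-j|\big)^{2\gamma}.$$
Therefore
$$\frac{E(Y^2)}{E(Y)^2}\le\frac1{mp(n)}+(64Q)^{2\gamma}\int_0^12(1-u)u^{-2\gamma}du=\frac1{mp(n)}+\frac{(64Q)^{2\gamma}}{(1-2\gamma)(1-\gamma)}.$$
Since $mp(n)\to\infty$, we get $P(Y>0)\ge1-e^{-Q}$ for large $n$.

When $Y>0$, item 4 provides a curve from some $x_i$ to $B_{3\alpha}^c$, covered by balls of $\xi(B_{9\alpha})$. A piece of it lies in $\{\alpha\le\|y\|\le3\alpha\}$ and has its endpoints at distance at least $2\alpha$. This piece contains a spread set of $\alpha\ge Qm$ points, which contradicts Proposition 3.4. Thus $\pi_\lambda\to0$ for all $\lambda<\lambda_c$, whatever $\nu$.

For the converse, note that $\pi_\lambda(L)\ge P_\lambda(\text{percolation})>0$ when $\lambda>\lambda_c$. By Lemma 3.1, $\pi_\lambda(L)>\varepsilon_*$ for all $L\ge L_*$ and $\lambda\in]\lambda_c,2\lambda_c]$. As $\pi_\lambda(L)$ is continuous in $\lambda$,
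$$\pi_{\lambda_c}(L)\ge\varepsilon_*\quad\text{for all }L\ge L_*.\tag{13}$$
This completes the proof. □

PROOF OF THEOREM 2.2. The first assertion implies the second by Theorem 2.1 and Lemma 3.1. The converse holds at every density, by Lemma 3.9 of [5].

Fix $\rho>0$ such that $B_\rho$ lies in a ball of $\xi$ with positive probability. Cover the sphere of radius $L$ by $CL^{d-1}$ balls of radius $\rho$. By (13) and FKG, $P_{\lambda_c}(D\ge L/2)\ge cL^{1-d}$ for large $L$. Hence $E_{\lambda_c}(D^{d-1})=\infty$. □

3.5. *Proof of nonpercolation at $\lambda_c$.* Here $\nu$ is arbitrary again. Proposition 2.1 of [14] implies the following. In a finite hypergraph whose hyperedges are open independently, with arbitrary probabilities, for every vertex $o$ and all vertex sets $A\ne\varnothing$ and $T$,
$$P(o\leftrightarrow T)\ge P(o\leftrightarrow A)\min_{a\in A}P(a\leftrightarrow T).\tag{14}$$
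We first transfer this to balls.

LEMMA 3.10. *Consider the union of a fixed finite configuration and of $\xi^r(W)$, with $W$ bounded. Let $O,T$ be open balls and let $A$ be a finite set of points. If $P(a\leftrightarrow T)\ge1-\kappa$ for all $a\in A$, then $P(O\leftrightarrow T)\ge P(O\leftrightarrow A)-\kappa$.*

PROOF. Take as vertices the points of $A\cup2^{-n}\mathbb Z^d$ in a large bounded set. Declare a set of vertices open if it is the trace of $O$ or of a ball of the configuration. Distinct sets are open independently. A hypergraph connection from a vertex $o\in O$ to $T$ implies $O\leftrightarrow T$. Conversely, each connection in the statement, when it occurs, occurs in the hypergraph for all large $n$, because the balls are open and finitely many. Apply (14) and let $n\to\infty$. □

The next lemma extends a connection through an unexplored region. It follows Lemma 10 of [10] and its versions in [14, 15]. The quantity $\Phi_j$ in its proof corresponds to the crossing weight of [15].

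LEMMA 3.11. *Assume that $P_\lambda(\text{percolation})>0$, and let $\varepsilon\in]0,1[$. There exist $\lambda'<\lambda$ and $0<r\le N$ such that the following hold at density $\lambda'$, with $O=B_N$.*

1. *If $\|z\|\le4N$, then $P(O\leftrightarrow B(z,N)\text{ in }\xi^r(B_{5N}))\ge1-\varepsilon$.*
2. *Let $u\ge N$, $u'\ge\max(N,u-N)$ and $\|z-z'\|\le N$, with $O\cap B(z,u+2N)=\varnothing$. Let $W\supset B(z,u+6N)$ be bounded. Let $\omega$ be the union of $\xi^r(W)$ and of finitely many fixed balls, of radii at most $r$, centered outside $W$. Then, in $\omega$,*
$$P(O\leftrightarrow B(z',u'))\ge P(O\leftrightarrow B(z,u))-\varepsilon.$$

PROOF. *Step 1: the constants.* Put $\kappa=\varepsilon/5$. By ergodicity, $B_n$ meets an unbounded component with $P_\lambda$-probability tending to $1$. A sphere of radius at most $4N$ is covered by boundedly many balls of radius $N$ centered on it. By the square root trick and isotropy, we can therefore fix $n$ with the following property. For all $N\ge n$ and $\|v\|\le4N$, with $P_\lambda$-probability at least $1-\kappa^2/3$, one has $B_n\leftrightarrow B(v,N)$ through balls meeting $B_{4N}$.

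Fix $\rho$ with $\nu(]\rho/2,\rho])>0$. For a ball $U$ of radius at least $n$ and $x\in U$, let $G_x$ be the event that $\xi^\rho(U)$ covers $U\cap B(x,2n)$. This set is covered by boundedly many balls of radius $\rho/4$ centered in it. By FKG, $P(G_x)\ge p>0$, uniformly in $U$, $x$ and the density in $[\lambda/2,\lambda]$.

Let $C_3=1+\lambda\operatorname{vol}(B_{4n+2\rho})$, $k=4C_3/(p^2\kappa)$ and $K=\lceil e^k/\kappa\rceil$. Take $N$ large and $r=N/(2K)\ge\rho$. By (1), discarding the radii above $r$ costs at most $\kappa^2/3$ in the estimate above. Then take $\lambda'\in]\lambda/2,\lambda[$ so close to $\lambda$ that
$$P_{\lambda'}\big(B_n\leftrightarrow B(v,N)\text{ in }\xi^r(B_{5N})\big)\ge1-\kappa^2\quad\text{whenever }\|v\|\le4N.\tag{15}$$
This gives item 1. We turn to item 2, and write $T=B(z',u')$.

*Step 2: a layer with many entrances.* For $1\le j\le K$, let $U_j=B(z,u+2jr)$. Let $\Gamma_j$ be the union of $O$ and its cluster among the balls of $\omega$ centered outside $U_j$. Given these balls, let $\Phi_j$ be the mean number of balls of $\xi^r(U_j)$ that meet $\Gamma_j$.

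Let $H_j$ be the event that $\Phi_j>0$ and yet no such ball is present. On $H_j$, the whole cluster of $O$ is $\Gamma_j$, and its distance to $z$ lies in $[u+(2j-1)r,u+(2j+1)r[$. The $H_j$ are therefore disjoint. Since $P(H_j)\ge e^{-k}P(0<\Phi_j\le k)$, we can fix $j$ with $P(0<\Phi_j\le k)\le\kappa$. Almost surely, $O\leftrightarrow B(z,u)$ implies $\Phi_j>0$. Thus
$$P(\Phi_j>k)\ge P(O\leftrightarrow B(z,u))-\kappa.\tag{16}$$

*Step 3: relays.* Let $U=U_j$ and $\zeta=\xi^r(U)$. A ball of $\zeta$ with center $x$ is a *relay* if the other balls of $\zeta$ realize $G_x$. It is *good* if $P(x\leftrightarrow T\mid\zeta)\ge1-\kappa$.

Fix a set $\Gamma$ met on average by $\Phi>k$ balls of $\zeta$. Let $Y$ count the relays meeting $\Gamma$, and let $Y'$ count those among them that are not good. The event $G_x$ depends only on centers within distance $2n+\rho$ of $x$. The Mecke formula thus gives $E(Y)\ge p\Phi$ and $\operatorname{Var}(Y)\le C_3\Phi$. Hence $P(Y\le E(Y)/2)\le\kappa$.

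The convex set $U\cap B(x,2n)$ contains a ball $B(x',n)$, and $T$ contains a ball of radius $N$ centered within distance $4N$ of $x'$. On $G_x$, a connection from $B(x',n)$ to $T$ gives one from $x$. By (15) and FKG,
$$P(G_x,\ x\not\leftrightarrow T)\le\kappa^2P(G_x).$$
The Mecke formula then gives $\kappa E(Y')\le\kappa^2E(Y)$, so that $P(Y'\ge E(Y)/2)\le2\kappa$. Altogether, a good relay meets $\Gamma$ with probability at least $1-3\kappa$.

Let $A$ be the set of centers of good relays. It is a function of $\zeta$, and $\Gamma_j$ is independent of $\zeta$. Hence $P(O\leftrightarrow A)\ge P(\Phi_j>k)-3\kappa$. Lemma 3.10, applied given $\zeta$, yields $P(O\leftrightarrow T)\ge P(O\leftrightarrow A)-\kappa$. We conclude by (16). □

PROOF OF THEOREM 2.3. It suffices to show that percolation at a density $\lambda$ implies percolation at some $\lambda'<\lambda$. Let $\delta=1/120$, and fix $K$ with $(1-\delta)^K\le\delta$. Apply Lemma 3.11 with $\varepsilon=\delta/(200(K+1))$. We work with $\xi^r$ at density $\lambda'$.

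Put $u_j=10jN$ and $\Lambda=10u_{K+1}$. For $v\in\mathbb Z^2\subset\mathbb R^d$, let $Q_v=\Lambda v+[-\Lambda/2,\Lambda/2[^d$. For neighbors $v,w$, let
$$z_{vw}=\Lambda(v+w)/2,\qquad H_{vw}(j)=Q_v\cap B(z_{vw},u_j).$$
We reveal the balls region by region, according to their centers. At any time, $\eta$ denotes the revealed configuration, regarded as fixed. Say that $v$ has *prepared* $w$ if, for some $2\le j\le K+1$, the half-ball $H_{vw}(j)$ is unrevealed and
$$P\big(O\leftrightarrow B(z_{vw},u_j-8N)\text{ in }\eta\cup\xi^r(H_{vw}(j))\big)\ge1-\delta.\tag{17}$$
A site is accepted if its test prepares all its untested neighbors. The half-ball in (17) is left untouched unless $w$ is tested from $v$, and (17) persists as $\eta$ grows.

Let us test $w$ from an accepted neighbor $v$. The cube $Q_w$ is still unrevealed. Let $W_0$ be $Q_w\cup H_{vw}(j)$ with the half-balls $H_{ww'}(K+1)$ removed, for all untested neighbors $w'$. Fix one such $w'$, and put $W=W_0\cup H_{ww'}(K+1)$.

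Starting from (17), we apply item 2 of Lemma 3.11 repeatedly in $\eta\cup\xi^r(W)$. We first shrink the target ball to radius $N$. We then move it straight to $\Lambda w$, and from there toward $z_{ww'}$, stopping at distance $8N$. The balls $B(z,u+6N)$ all stay in $W$, and there are fewer than $2\Lambda/N=\delta/\varepsilon$ applications. The events
$$A_i=\{O\leftrightarrow B(z_{ww'},u_i-8N)\text{ in }\eta\cup\xi^r(W)\},\qquad2\le i\le K+1,$$
therefore hold simultaneously with probability at least $1-2\delta$. For $w=0$ there is no $H_{vw}(j)$, and we obtain the same bound by starting from item 1 with $z=4Nw'$.

Now reveal $W_0$. Then reveal the layers of $H_{ww'}(K+1)$ from the outside in. Let $\mathcal F_i$ be generated by $\xi^r(W\setminus H_{ww'}(i))$, and stop at the first $i$ among $K+1,K,\dots,2$ for which $P(A_i\mid\mathcal F_i)\ge1-\delta$. If there is one, $w'$ is prepared.

Since the radii are at most $N$, the event $A_i$ belongs to $\mathcal F_{i-1}$. By successive conditioning, the probability that all the $A_i$ occur and we never stop is at most $(1-\delta)^K\le\delta$. Thus $w'$ is prepared with probability at least $1-3\delta$. Doing this for each $w'$, we accept $w$ with conditional probability at least $1-12\delta=9/10$.

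By the exploration principle, infinitely many sites are accepted with positive probability. Whenever (17) holds, the revealed balls connect $O$ to $B(z_{vw},u_j+r)$. The cluster of $O$ is then unbounded, so percolation has positive probability at $\lambda'$. □

REMARK. These results decide whether $E_\lambda(D^s)$ is finite in all cases but one: $\lambda=\lambda_c$, $s<d-1$ and $E(R^{d+s})<\infty$. That case depends on the rate of decay of the critical one-arm probability, and we do not settle it.
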